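# Fefferman's SAK principle in the Weyl–Hörmander calculus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in every dimension Fefferman's conjecture on the comparison of pseudo-differential operators of order two: if $|a|\le b$, then $\|a^{\mathrm w}u\|\le C(\|b^{\mathrm w}u\|+\|u\|_{H^\varepsilon})$ for all $\varepsilon>0$. This was known in dimension one. The result holds for every admissible metric on phase space. The pointwise inequality may be replaced by a comparison on testing boxes, or by an inequality between quadratic forms, which is also necessary. The main theorem follows from a stronger one: $a^{\mathrm w}$ is almost diagonal in the dyadic spectral decomposition of $b^{\mathrm w}$.

## 1. Introduction and results

The harmonic oscillator gives a first example of an inequality between symbols that survives quantization. For $u\in\mathcal S(\mathbf R)$ and $D=-i\partial_x$, integration by parts gives
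$$\|(D^2+x^2)u\|^2=\|D^2u\|^2+\|x^2u\|^2+2\|xDu\|^2-2\|u\|^2 .$$
Thus the operator with symbol $\xi^2+x^2$ controls those with the smaller symbols $\xi^2$, $x^2$ and $x\xi$.

Fefferman [Fe] proposed that this is a general phenomenon. His *SAK principle* predicts that an a priori estimate between two operators can be read off by comparing their symbols on testing boxes, which are images of a unit cell under canonical transformations. For symbols $a,b\in S^2_{1,0}$ it leads to the conjecture
$$|a|\le b\quad\Longrightarrow\quad \|a^{\mathrm w}u\|\le C_\varepsilon\big(\|b^{\mathrm w}u\|+\|u\|_{H^\varepsilon}\big)\quad\text{for all }\varepsilon>0. \tag{1.1}$$
The Fefferman–Phong inequality [FP1] compares the quadratic forms of $a^{\mathrm w}$ and $b^{\mathrm w}$, but an operator inequality cannot be squared. Applied to $b^2-a^2$ for real $a$, it gives (1.1) with $\varepsilon=1$ only. Hérau [He] proved (1.1) in dimension one. To our knowledge, it has remained open in higher dimensions.

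Fefferman and Phong approach such questions by cutting phase space into boxes and bending each box by a canonical transformation. Bending requires Egorov's theorem [Eg] with a remainder two orders below the symbol, and with constants that do not depend on the box. Prouff [Pr] has established a theorem of this kind for general metrics on phase space. In this paper we use cutting and bending to prove (1.1) in all dimensions, in the general framework of [Pr].

### 1.1. Notation and conventions

Points of the phase space $\mathbf R^{2d}$ are denoted by $\rho$, the Weyl quantization by $c^{\mathrm w}$, and the Moyal product by $\#$. We write $H_f=\{f,\cdot\}$, so that $H_{\xi_i}=\partial_{x_i}$. The norm $\|\cdot\|$ is that of $L^2$, and $u,v$ in estimates are Schwartz functions.

Admissible metrics $g$, admissible weights, the gain function $h_g\le1$ and the classes $S(m,g)$ are as in [Pr], [Le] and [Hö, Chapter 18]. We write $H^s_g$ for the Sobolev space $H(h_g^{-s},g)$ of [BC]. For $g=|dx|^2+\langle\xi\rangle^{-2}|d\xi|^2$, one has $S(h_g^{-2},g)=S^2_{1,0}$ and $H^s_g=H^s$.

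If $0\le b\in S(h_g^{-2},g)$, then $b^{\mathrm w}$ is bounded from below (Proposition 2.1). We fix a constant $C_b$ such that
$$E_b(u):=(b^{\mathrm w}u,u)+C_b\|u\|^2\ge\|u\|^2 .$$

We often work with *families* of symbols, metrics and parameters. All constants, seminorm bounds and structure constants are then understood to be independent of the member of the family, in hypotheses as well as in conclusions.

### 1.2. Assumptions and main result

Let $g$ be admissible, $0<\varepsilon\le1$, and $a,b\in S(h_g^{-2},g)$ with $b\ge0$. We consider two ways of saying that $b$ dominates $a$.

**Assumption A** (Quadratic forms). $|(a^{\mathrm w}u,u)|\le C\big(E_b(u)+\|u\|^2_{H_g^{\varepsilon/2}}\big)$ for all $u$.

A *testing box* with constants $(C_\alpha)$ and center $\rho$ is the image $Q$ of the closed unit ball of $\mathbf R^{2d}$ under a symplectic embedding $\Psi$ such that $\Psi(0)=\rho$ and
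$$|\partial^\alpha\Psi|_{g_\rho}\le C_\alpha\, h_g(\rho)^{\varepsilon|\alpha|/2},\qquad\alpha\neq0 .$$
This notion is modeled on those of [FP2, Fe].

**Assumption B** (Testing boxes). For every sequence $(C_\alpha)$ there is $C$ such that all testing boxes with these constants satisfy $\max_Q|a|\le C\big(\max_Q b+h_g(\rho)^{-\varepsilon}\big)$.

Both assumptions hold when $|a|\le b$. For Assumption A, apply Proposition 2.1 to $b\pm\operatorname{Re}a$ and $b\pm\operatorname{Im}a$.

**Theorem I.** *Let $g$ be an admissible metric on $\mathbf R^{2d}$, let $0<\varepsilon\le1$, and let $a,b\in S(h_g^{-2},g)$ with $b\ge0$. If Assumption A or Assumption B holds, then*
$$\|a^{\mathrm w}u\|+\|\bar a^{\mathrm w}u\|\le C\big(\|b^{\mathrm w}u\|+\|u\|_{H^\varepsilon_g}\big),\qquad u\in\mathcal S(\mathbf R^d). \tag{1.2}$$
*Conversely, (1.2) implies Assumption A.*

### 1.3. Comments

- Nothing is assumed about the zero set of $b$. It may be singular and of infinite type, and $b$ need not be a sum of squares of smooth symbols.
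- Estimate (1.1) is false for $\varepsilon=0$; see Section 8.2.
- One step of the proof uses compactness, so the constants are not explicit. We do not discuss whether Assumption B is necessary.

### 1.4. Examples of application

The first corollary is Fefferman's conjecture, in the form proved in [He] for $d=1$.

**Corollary 1.1.** *Let $a,b\in S^2_{1,0}(\mathbf R^{2d})$ with $|a|\le b$. For all $s\in\mathbf R$ and $\varepsilon>0$,*
$$\|a^{\mathrm w}u\|_{H^s}\le C\big(\|b^{\mathrm w}u\|_{H^s}+\|u\|_{H^{s+\varepsilon}}\big).$$

For subelliptic operators the loss disappears.

**Corollary 1.2.** *Let $a,b\in S(h_g^{-2},g)$ with $b\ge0$. Suppose that $\|u\|^2_{H_g^\delta}+|(a^{\mathrm w}u,u)|\le CE_b(u)$ for some $\delta\in(0,1]$. Then $\|a^{\mathrm w}u\|\le C(\|b^{\mathrm w}u\|+\|u\|)$.*

Finally, the $L^2$ estimate of Rothschild and Stein [RS] holds with an arbitrarily small loss when no bracket condition is assumed.

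**Corollary 1.3.** *Let $X_1,\dots,X_n$ be real vector fields on $\mathbf R^d$ whose coefficients are bounded with all their derivatives, and let $L=\sum X_j^2$. Then $\|X_iX_ju\|\le C_\varepsilon(\|Lu\|+\|u\|_{H^\varepsilon})$ for all $\varepsilon>0$.*

### 1.5. Almost diagonalization

Theorem I is deduced from a more precise statement for flat metrics.

**Theorem II.** *Fix $0<\varepsilon\le1$. Consider a family of triples $(\Lambda,a,b)$ with $\Lambda\ge1$, $a,b\in S(\Lambda^2,\Lambda^{-1}|d\rho|^2)$ and $b\ge0$, which satisfies Assumption A or Assumption B. Choose $C_1$ so that $P:=b^{\mathrm w}+C_1\Lambda^\varepsilon\ge\Lambda^\varepsilon$. For $j\ge0$ put $\mu_j=2^j\Lambda^\varepsilon$ and $\Pi_j=\mathbf 1_{[\mu_j,2\mu_j)}(P)$. Then for every $l$,*
$$\|\Pi_i\,a^{\mathrm w}\,\Pi_j\|\le C_l\,2^{-l|i-j|}\min(\mu_i,\mu_j). \tag{1.3}$$
*Consequently, $\|P^s a^{\mathrm w}P^{-s-1}\|\le C_s$ for every $s\in\mathbf R$.*

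In particular $(a^{\mathrm w})^lP^{-l}$ is bounded for every $l$. Hence, if $0\le a\le b$, the spectral subspaces are nested in the same way as the sublevel sets of the symbols: for $\mu\ge\Lambda^\varepsilon$ and $t\geq 1$,
$$\|\mathbf 1(a^{\mathrm w}\ge t\mu)\,\mathbf 1(b^{\mathrm w}\le\mu)\|\le C_l\,t^{-l}.$$

### 1.6. Idea of proof

We fix an energy $\mu\ge\Lambda^\varepsilon$ and prove an estimate that loses many powers of $b^{\mathrm w}$ but is uniform in $\mu$:
$$\big\|(b^{\mathrm w}/\mu)^l(a^{\mathrm w}/\mu)u\big\|\le C\sum_{j\le N}\big\|(b^{\mathrm w}/\mu)^ju\big\|. \tag{1.4}$$
On the spectral subspace $b^{\mathrm w}\le2\mu$ the value of $N$ is irrelevant, and (1.3) follows.

Because losses are allowed, we never need to diagonalize $b^{\mathrm w}$. It is enough to decompose phase space into curved boxes on which $a/\mu$ and $b/\mu$ are standard symbols of some size $\lambda^2$, and on which $b^{\mathrm w}/\mu$ is subelliptic with gain $\lambda^\delta$. The exponent $\delta>0$ may be very small. Such boxes are reached after at most $d$ applications of Egorov's theorem. Each application costs an error $O(1)$, and each straightens one momentum variable controlled by $b$. The condition $\mu\ge\Lambda^\varepsilon$ makes the symbols nearly polynomial in the dual position variable.

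### 1.7. Related works

The closest earlier result is [He]. The scheme of Section 5 is that of Fefferman and Phong [FP1, FP2, Fe]: a Calderón–Zygmund decomposition, a canonical transformation, an average over the straightened variable, and an induction on the dimension. We run it at a fixed energy and stop as soon as the operator is subelliptic.

Section 4 uses Kohn's commutator argument [Ko] and the idea of Oleĭnik and Radkevič [OR] of treating the derivatives of a nonnegative symbol as vector fields. That hypoellipticity and scale invariance together give maximal estimates is familiar on nilpotent groups [Fo, HN]. Here uniformity in $\mu$ replaces the dilations. For subelliptic differential operators, sharp estimates go back to [RS] and [FS].

### 1.8. Plan of the article

Section 2 collects the tools. Section 3 introduces the local models and a gluing lemma. Section 4 treats the subelliptic models, and Section 5 reduces the general ones to them. Theorems II and I are proved in Sections 6 and 7, and the examples in Section 8. Appendix A proves the versions of the theorems of Egorov and Darboux that we use.

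## 2. The Weyl–Hörmander calculus

### 2.1. Pseudo-differential calculus

We use the following facts from [Hö, Sections 18.4–18.6] and [Le, Chapter 2].

If $c_i\in S(m_i,g)$, then $c_1\#\cdots\#c_l\in S(m_1\cdots m_l,g)$. This symbol has an expansion whose terms are differential expressions in the $c_i$, and the remainder after $N$ terms lies in $S(m_1\cdots m_l\,h_g^N,g)$. Two products with the same expansion therefore agree to all orders in $h_g$. We refer to this as *locality*. Moreover,
$$c_1\#c_2-c_2\#c_1+i\{c_1,c_2\}\in S(m_1m_2h_g^3,g),$$
and
$$\chi\#c\#\chi-\chi^2c\in S(1,g)\qquad\text{for }\chi\in S(1,g),\ c\in S(h_g^{-2},g). \tag{2.1}$$
Symbols in $S(1,g)$ give bounded operators on $L^2$.

The expansion and the $L^2$ bound also hold for symbols with values in bounded operators between Hilbert spaces. In particular, a bounded sequence in $S(m,g)$ defines a diagonal $\mathcal L(\ell^2)$-valued symbol. If the supports have bounded overlap, it also defines a column symbol and a row symbol.

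If $c\in S(h_g^{-s},g)$, then $c^{\mathrm w}$ maps $H^{t}_g$ to $H_g^{t-s}$, and $|(c^{\mathrm w}u,u)|\le C\|u\|^2_{H_g^{s/2}}$. Affine symplectic changes of variables are implemented exactly by unitary operators.

Put $U_r(\rho_0)=\{\rho:|\rho-\rho_0|_{g_{\rho_0}}<r\}$. By rescaling a fixed radial function we obtain cutoffs $0\le\chi_{r,\rho_0}\le1$, supported in $U_r(\rho_0)$ and equal to $1$ on $U_{r/2}(\rho_0)$. We write $\chi_r$ when the center is clear. If $0<r'\le r$ and $r$ is small, any set $E$ is covered by balls $U_{r'}(\rho_\nu)$, $\rho_\nu\in E$, such that the balls $U_r(\rho_\nu)$ have bounded overlap.

### 2.2. Nonnegative symbols

If $f\ge0$ on $\mathbf R^n$ and $|f''|\le C$, then $|\nabla f|^2\le2Cf$, so $\sqrt f$ is Lipschitz. This is Glaeser's inequality. If $f\ge 0$ is only bounded in $C^2$ of a ball, then $|\nabla f|^2\le Cf$ on the half ball. In particular $|\nabla b|_g^2\le Cmb$ when $0\le b\in S(m,g)$.

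**Proposition 2.1** (Fefferman–Phong; [FP1], [Hö, Theorem 18.6.8]). *If $0\le b\in S(h_g^{-2},g)$, then $b^{\mathrm w}\ge-C$, where $C$ depends only on the structure constants of $g$ and on seminorms of $b$.*

Let $p\in S(h_g^{-1},g)$ be real, or a column with real entries. Then $p^*\#p-|p|^2\in S(1,g)$. Applying Proposition 2.1 to $Cb-|p|^2$ gives
$$|p|^2\le Cb\quad\Longrightarrow\quad\|p^{\mathrm w}u\|^2\le C'E_b(u). \tag{2.2}$$

### 2.3. Canonical transformations

**Proposition 2.2** (Egorov). *Let $\Lambda\ge1$ and $\gamma=\Lambda^{-1}|dY|^2$ on $\mathbf R^{2n}$. Let $(q_t)_{0\le t\le1}$ be a smooth family of real symbols in $S(\Lambda,\gamma)$, and let $\phi$ be the time-one map of its Hamiltonian flow. There are a unitary operator $\mathcal U$ and a continuous linear map $\mathcal E$ on $S(1,\gamma)$ such that*
$$\mathcal U^*c^{\mathrm w}\mathcal U=(\mathcal Ec)^{\mathrm w},\qquad \mathcal Ec-c\circ\phi\in S(\Lambda^{-2},\gamma).$$
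*For every $N$, the symbol $\mathcal Ec$ is supported in $\phi^{-1}(\operatorname{supp}c)$ modulo $S(\Lambda^{-N},\gamma)$. All bounds are uniform in $\Lambda$.*

By linearity, this applies to symbols depending on further phase space variables, on which $\mathcal U$ and $\phi$ do not act.

**Lemma 2.3** (Darboux). *Let $(y,\eta)$ be the first pair of symplectic coordinates on $\mathbf R^{2n}$. Consider a family of real functions $p$, bounded in $C^\infty$ of the unit ball, with $dp(0)=d\eta$. There are real Hamiltonians $q_t$, bounded in $C_c^\infty$, whose time-one map $\phi$ fixes $0$ and satisfies $p\circ\phi=p(0)+\eta$ on a fixed neighborhood of $0$.*

## 3. Local models

Fix an integer $k\ge1$. A *system* is a tuple of symbols $(b,a_1,\dots,a_k)$. We write
$$B=b^{\mathrm w},\qquad T=a_1^{\mathrm w}\cdots a_k^{\mathrm w},$$
and the letter $c$ stands for any symbol of the system.

### 3.1. Regularity and gluing

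**Definition 3.1.** Consider a family of systems, each equipped with a center $\rho_0$ and a constant metric. It is *regular* if for every small $r>0$ there are $r'\in(0,r]$, $N$ and $C$ such that
$$\|\chi_{r'}^{\mathrm w}Tu\|\le C\Big(\sum_{j=0}^N\|\chi_r^{\mathrm w}B^ju\|+\|u\|\Big). \tag{3.1}$$

**Lemma 3.2** (Gluing). *Let $G$ be an admissible metric and $\omega\ge1$ an admissible weight with $h_G\le1/\omega$. Consider a system in $S(\omega^2,G)$, a set $E$, and $r_0>0$. Suppose that to each $\rho_1\in E$ is attached a system in $S(\omega^2,G)$ that agrees with the given one on $U_{r_0}(\rho_1)$. Suppose that these systems, with centers $\rho_1$ and metrics $G_{\rho_1}$, form a regular family.*

*Let $\psi_0,\psi_1\in S(1,G)$, with $\operatorname{supp}\psi_0\subset E$ and $\psi_1=1$ on all the balls $U_{r_0}(\rho_1)$. Then for some $N$,*
$$\|\psi_0^{\mathrm w}Tu\|\le C\Big(\sum_{j=0}^N\|\psi_1^{\mathrm w}B^ju\|+\|u\|\Big).$$

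*Proof.* Take $r\le r_0$ small, and let $r',N$ be given by (3.1). Choose $\rho_\nu\in E$ so that the balls $U_{r'/2}(\rho_\nu)$ cover $E$ and the balls $U_{2r}(\rho_\nu)$ have bounded overlap. Let $\varphi_\nu,\varphi_\nu',\varphi_\nu''$ be the cutoffs at $\rho_\nu$ with radii $r',r,2r$, and let $T_\nu,B_\nu$ be the operators attached to $\rho_\nu$.

By locality, the columns
$$\big(\varphi_\nu^{\mathrm w}T_\nu\varphi_\nu''^{\,\mathrm w}-\varphi_\nu^{\mathrm w}T\big)_\nu
\qquad\text{and}\qquad
\big(\varphi_\nu'^{\,\mathrm w}B_\nu^j\varphi_\nu''^{\,\mathrm w}-\varphi_\nu'^{\,\mathrm w}\psi_1^{\mathrm w}B^j\big)_\nu$$
have symbols in $S(1,G)$, and hence are bounded. Apply (3.1) to $\varphi_\nu''^{\,\mathrm w}u$, square and sum over $\nu$. This gives
$$\sum_\nu\|\varphi_\nu^{\mathrm w}Tu\|^2\le C\Big(\sum_{j\le N}\|\psi_1^{\mathrm w}B^ju\|^2+\|u\|^2\Big).$$

The column $\varphi=(\varphi_\nu)$ satisfies $|\varphi|\ge1$ on $\operatorname{supp}\psi_0$. The elliptic parametrix construction, starting from $\psi_0|\varphi|^{-2}\varphi^*$, gives a row $e\in S(1,G)$ with $\psi_0-e\#\varphi\in S(\omega^{-2k},G)$. The symbol of $T$ lies in $S(\omega^{2k},G)$, so the lemma follows. ∎

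### 3.2. Configurations

Fix an integer $K\ge1$. For $0\le m\le d$, write $\rho=(x,\xi,Y)\in\mathbf R^m\times\mathbf R^m\times\mathbf R^{2(d-m)}$. For $\lambda\ge1$ and $0<\kappa\le1$, put
$$g_{m,\lambda}=|dx|^2+\lambda^{-2}|d\xi|^2+\kappa\lambda^{-1}|dY|^2 .$$
This metric has gain at most $1/\lambda$, and it is bounded by the Euclidean metric.

For $0\le i\le m$, let $\mathcal A_i$ be the set of $\alpha\in\{0,\dots,K-1\}^m$ with $\alpha_l=0$ for $l>i$. Given $b$, put
$$M_i=1+\sum_{\alpha\in\mathcal A_i}|\partial_x^\alpha b| .$$

**Definition 3.3.** A *configuration of rank $m$* consists of parameters $\kappa,\lambda$, a system and a center $\rho_0$, with the metric $g=g_{m,\lambda}$, such that:

- **(C1)** $\lambda^2\kappa^K\le C$, all the symbols lie in $S(\lambda^2,g)$, and $b\ge0$.
- **(C2)** For $1\le i\le m$, each $\partial_{x_i}^Kc$ satisfies the estimates of $S(1,g)$ on $U_R(\rho_0)$.
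- **(C3)** For $1\le i\le m$, $\xi_i^2\le CM_{i-1}$ on $U_R(\rho_0)$.

The radius $R\in(0,1]$ is common to the family. A family of configurations is *terminal* if $\lambda^2\le CM_m(\rho_0)$.

For configurations, $\|T\|$ and $\|B^j\|$ are bounded by powers of $\lambda$, and the errors coming from locality are $O(\lambda^{-\infty})$. Hence $r'$ in (3.1) may be replaced by any fixed number in $(0,r'/2]$, and a finite union of regular families is regular. Adding a bounded constant to $b$ does not affect regularity.

## 4. Subelliptic configurations

**Proposition 4.1.** *A terminal family is regular.*

We first show that (C3) implies a bracket condition.

**Lemma 4.2.** *Consider a Poisson bracket with constant coefficients, possibly degenerate, on a vector space whose coordinates include $x_1,\dots,x_m$. Let $\zeta_1,\dots,\zeta_m$ be affine functions with $H_{\zeta_i}=\partial_{x_i}$. Let $\beta\ge0$ be smooth, and suppose that near $0$*
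$$\zeta_i^2\le C\sum_{\alpha\in\mathcal A_{i-1}}|\partial_x^\alpha\beta|,\qquad1\le i\le m. \tag{4.1}$$
*Suppose that $H_{q_1}\cdots H_{q_l}\beta(0)=0$ whenever $l\ge0$ and $q_1,\dots,q_l$ are first partial derivatives of $\beta$. Then $\partial_x^\alpha\beta(0)=0$ for all $\alpha$.*

*Proof.* Let $I$ be the set of real germs $f$ such that $H_{q_1}\cdots H_{q_l}f(0)=0$ for all such choices. Equivalently, $f\circ\gamma$ vanishes to infinite order at $0$ for every map
$$\gamma(\tau)=\exp(\tau_lH_{q_l})\circ\cdots\circ\exp(\tau_1H_{q_1})(0).$$
Indeed, the derivatives of $f\circ\gamma$ at $0$ are the numbers $H_{q_1}^{n_1}\cdots H_{q_l}^{n_l}f(0)$.

Let $J$ be the set of $f\in I$ such that each first partial derivative $f'$ satisfies $f'\in I$ and $H_{f'}I\subset I$. We have $\beta\in I$ by hypothesis. The second description of $I$ and Glaeser's inequality give $\beta'\in I$, and the first description gives $H_{\beta'}I\subset I$. So $\beta\in J$. If $\partial_{x_i}$ preserves $I$, it also preserves $J$, because $H_{\partial_{x_i}f'}=[\partial_{x_i},H_{f'}]$.

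We prove by induction on $i$ that $\partial_{x_i}$ preserves $I$, which implies the lemma. By the induction hypothesis, $f=\partial_x^\alpha\beta$ lies in $J$ for each $\alpha\in\mathcal A_{i-1}$. Let $\varphi\in I$, fix $\gamma$, and put $Z=\gamma(\tau)$ and $z=H_\varphi(Z)$. The components of $f''(Z)z$ are the values at $Z$ of the functions $H_\varphi f'=-H_{f'}\varphi$, which lie in $I$. Taylor's formula gives, for small $t\ge0$,
$$f(Z+tz)=O(|\tau|^\infty+t^3).$$
Applying (4.1) at $Z$ and at $Z+tz$, we obtain
$$t^2|\partial_{x_i}\varphi(Z)|^2=|\zeta_i(Z+tz)-\zeta_i(Z)|^2=O(|\tau|^\infty+t^3).$$
Taking $t=|\tau|^N$ with $N$ arbitrary shows that $\partial_{x_i}\varphi\in I$. ∎

*Proof of Proposition 4.1.* Members with bounded $\lambda$ satisfy (3.1) trivially, so we may assume that $\lambda$ is large.

*Step 1: An elliptic bracket.* Use the variables $x$, $\zeta=\xi/\lambda$ and $\tilde Y=(\kappa/\lambda)^{1/2}Y$. In these variables $\beta=b/\lambda^2$ is bounded with all its derivatives, and
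$$\lambda\{\cdot,\cdot\}=\{\cdot,\cdot\}_{x,\zeta}+\kappa\{\cdot,\cdot\}_{\tilde Y}.$$
We form the functions $H_{q_1}\cdots H_{q_l}\beta$ with this bracket. We claim that there is $n$ such that, if $\lambda\ge n$, one of them with $l\le n$ has modulus at least $1/n$ at $\rho_0$.

Otherwise, choose a counterexample for each $n$ and place the origin at $\rho_0$. The values $\zeta(\rho_0)$ are bounded by (C3). Along a subsequence, $\kappa$ and $\zeta(\rho_0)$ converge, and $\beta$ converges in $C^\infty_{\rm loc}$. By (C3), the limit satisfies the hypotheses of Lemma 4.2. Its conclusion contradicts the fact that the family is terminal.

*Step 2: A subelliptic estimate.* Let $q$ be a first derivative of $\beta$ in the variables of Step 1, and put $X=\lambda q^{\mathrm w}$. Since $\beta^2+q^2\le C\beta$, (2.2) gives
$$\|Xu\|^2+\lambda^2\|\beta^{\mathrm w}u\|^2\le CE_b(u).$$
Suppose that a real $f\in S(1,g)$ satisfies $\|f^{\mathrm w}u\|\le C\lambda^{-\theta}E_b(u)^{1/2}$ with $0<\theta\le1$. Put $f_1=\lambda\{q,f\}\in S(1,g)$. Then $f_1^{\mathrm w}=i[X,f^{\mathrm w}]+O(\lambda^{-1})$, so
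$$\|f_1^{\mathrm w}u\|^2\le\|f^{\mathrm w}u\|\,\|Xf_1^{\mathrm w}u\|+\|Xu\|\,\|f^{\mathrm w}f_1^{\mathrm w}u\|+C\lambda^{-1}\|u\|^2\le C\lambda^{-\theta}E_b(u).$$
Here we used $[X,f_1^{\mathrm w}]=O(1)$ and $[f^{\mathrm w},f_1^{\mathrm w}]=O(\lambda^{-1})$.

Starting from $f=\beta$, we reach the function of Step 1 with the exponent $\delta=2^{-n}$. That function is elliptic on a ball of fixed radius around $\rho_0$. For small $r$ we therefore have
$$\|\chi_r^{\mathrm w}v\|\le C\lambda^{-\delta}E_b(v)^{1/2}. \tag{4.2}$$

*Step 3: Iteration.* With $\chi=\chi_{r/2}^{\mathrm w}$,
$$(B\chi u,\chi u)=\operatorname{Re}(\chi Bu,\chi u)+\tfrac12([\chi,[B,\chi]]u,u).$$
The double commutator has its symbol in $S(1,g)$. Apply (4.2), with radius $r/4$, to $v=\chi u$. By locality,
$$\|\chi_{r/4}^{\mathrm w}u\|\le C\lambda^{-\delta}\big(\|\chi_r^{\mathrm w}Bu\|+\|\chi_r^{\mathrm w}u\|\big)+O(\lambda^{-\infty})\|u\| .$$
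Using this inequality repeatedly, for $u,Bu,B^2u,\dots$, gives
$$\|\chi_{4^{-N}r}^{\mathrm w}u\|\le C\lambda^{-N\delta}\sum_{j\le N}\|\chi_r^{\mathrm w}B^ju\|+O(\lambda^{-\infty})\|u\| .$$
Choose $N\ge2k/\delta$ and $2r'=4^{-N}r$. Since $\|T\|\le C\lambda^{2k}$ and $\chi_{r'}^{\mathrm w}T=\chi_{r'}^{\mathrm w}T\chi_{2r'}^{\mathrm w}+O(\lambda^{-\infty})$, we obtain (3.1). ∎

## 5. Cutting and bending

So far the symbols $a_j$ have been unrelated to $b$. We now consider families of configurations with the following property.

- **(D)** For every $s>0$, $|a_j(\rho)|\le C_s\big(1+\sup_{|\rho'-\rho|\le s}b(\rho')\big)$ for all $j$ and all $\rho\in U_{R/2}(\rho_0)$.

The distance in the supremum is Euclidean.

### 5.1. Cutting

Take a family of rank $m$ satisfying (D). Fix $r\le R$ and put $s=r/40$. Constants may depend on $r$. Write $\rho_0=(x_0,\xi_0,Y_0)$.

The members with $|\xi_0|\ge s\lambda/2$ form a terminal family by (C3), and we set them aside. For the others, translate so that $x_0=0$ and $Y_0=0$, and define
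$$\Omega_t=\{|x|<t,\ |\xi|<t\lambda,\ |Y|<t(\lambda/\kappa)^{1/2}\}.$$
Then $U_{s/2}(\rho_0)\subset\Omega_s$ and $\Omega_{8s}\subset U_{r/2}(\rho_0)$. Put
$$V(Y)=\int_{|x|<8s}b(x,0,Y)\,dx,$$
with $V=b$ if $m=0$. We claim that
$$b\le C(1+|\xi|^2+V)\le C'M_m\qquad\text{on }\Omega_{8s}. \tag{5.1}$$

Indeed, by (C2), the function $b(\cdot,\xi,Y)$ differs by $O(1)$ on $\{|x|<8s\}$ from a polynomial of bounded degree. Its supremum is therefore at most $C(1+\int b\,dx)$. By Taylor's formula and (C2), this supremum is also at most $CM_m(x,\xi,Y)$ for each $x$. Finally, $\sqrt b$ is Lipschitz in $\xi$, because $\partial_\xi^2b$ is bounded. These three facts give (5.1).

Define
$$\omega=1+\min(|\xi|,\lambda)+V^{1/2}+\kappa^{-1}|V''|,\qquad G_\rho=g_{m,\omega(\rho)} .$$
By (C1), $\omega\le C\lambda$, and so $S(1,g)\subset S(1,G)$.

**Lemma 5.1.** *The metric $G$ and the weight $\omega$ are admissible, and $h_G\le1/\omega$. The symbols of the system satisfy the estimates of $S(\omega^2,G)$ on $\Omega_{6s}$.*

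*Proof.* We have $V\ge0$ and $|V^{(4)}|\le C\kappa^2$. If $|Z|\le2(\omega/\kappa)^{1/2}$, the inequalities $V(Y\pm Z)\ge0$ give
$$|V'Z+V'''Z^3/6|\le C\omega^2.$$
Comparing $Z$ with $Z/2$ yields
$$|V'|\le C\omega^{3/2}\kappa^{1/2},\qquad|V'''|\le C\omega^{1/2}\kappa^{3/2}. \tag{5.2}$$
Taylor's formula for $V$ and $V''$ now shows that
$$\omega(\rho')\le C\big(\omega(\rho)+|\xi-\xi'|+\kappa|Y-Y'|^2\big). \tag{5.3}$$
Used in both directions, (5.3) gives slow variation. It also gives temperance, because the symplectic dual metric satisfies $G^\sigma\ge|d\xi|^2+|dY|^2$.

By (5.1), (5.3) and (D), we have $|c|\le C\omega^2$ on $\Omega_{7s}$. Fix $\rho_1\in\Omega_{6s}$, put $\lambda_1=\omega(\rho_1)$, and consider
$$F(x,\xi,Y)=\lambda_1^{-2}\,c\big(\rho_1+(x,\lambda_1\xi,(\lambda_1/\kappa)^{1/2}Y)\big).$$
This function is bounded on a ball of fixed small radius. All its derivatives of order at least $mK+4$ are bounded there, for one of two reasons:

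- If the derivative contains some $\partial_{x_i}^K$, we use (C2).
- Otherwise it contains $\partial_\xi^\beta\partial_Y^\gamma$ with $|\beta|+|\gamma|\ge4$, and (C1) gives the bound $C(\lambda_1/\lambda)^{|\beta|+|\gamma|/2-2}\le C$.

By interpolation, all derivatives of $F$ at $0$ are bounded. ∎

Choose $r_0>0$ so small that $2r_0$ is a slow variation radius of $G$, and that the $G$-balls of radius $2r_0$ centered in $\Omega_s$ lie in $\Omega_{2s}$. For $\rho_1=(x_1,\xi_1,Y_1)\in\Omega_s$, the *cut* at $\rho_1$ consists of:

- the parameters $\kappa$ and $\lambda_1=\omega(\rho_1)$;
- the center $\rho_1$ and the radius $r_0$;
- the symbols $\chi_{2r_0,\rho_1}^2c$, where the cutoff is taken for the metric $G$.

By Lemma 5.1 and the bound $\lambda_1\le C\lambda$, the cuts form a family of configurations of rank $m$. They satisfy (D), because their symbols agree with the original ones on $U_{r_0}(\rho_1)$.

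**Lemma 5.2.** *If the family of cuts is regular, then the original family satisfies (3.1) for the chosen $r$.*

*Proof.* Choose real cutoffs $\psi,\psi_1\in S(1,g)$ as follows:

- $\psi=1$ on $\Omega_{4s}$, with support in $\Omega_{5s}$;
- $\psi_1=1$ on $\Omega_{2s}$, with support in $\Omega_{3s}$.

Apply Lemma 3.2 to the symbols $\psi^2c\in S(\omega^2,G)$, with $E=\Omega_s$ and with $\psi_0=\chi_{s/2,\rho_0}$ taken for the metric $g$. By locality for $g$, we may then remove $\psi$ and replace $\psi_1^{\mathrm w}$ by $\psi_1^{\mathrm w}\chi_{r}^{\mathrm w}$. ∎

### 5.2. Bending

Call a cut *nondegenerate* if $|V''(Y_1)|\ge\kappa\lambda_1/2$. This can only happen when $m<d$. The other cuts satisfy $1+|\xi_1|+V(Y_1)^{1/2}\ge\lambda_1/2$, so they form a terminal family by (5.1).

Consider a nondegenerate cut. From now on $c$ denotes one of its symbols. Translate $Y_1$ to $0$, and put
$$\Lambda_1=\lambda_1/\kappa,\qquad V_1(Z)=\lambda_1^{-2}V(\Lambda_1^{1/2}Z).$$
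By (5.2) and (C1), the nonnegative function $V_1$ is bounded in $C^\infty$ of every fixed ball.

There is a unit vector $e$ with $|V_1''(0)e|\ge1/2$. Put $p=\partial_eV_1/|V_1''(0)e|$. Then $|dp(0)|=1$, and $p^2\le CV_1$ on the unit ball by Glaeser's inequality. After an orthogonal symplectic change of the variables $Y=(y,\eta,Y')$, we have $dp(0)=d\eta$.

Let $q_t$ be given by Lemma 2.3. We apply Proposition 2.2 to the Hamiltonians $\Lambda_1q_t(\Lambda_1^{-1/2}Y)$, and then make the affine symplectic change of variables
$$x_{m+1}=\Lambda_1^{1/2}\lambda_1^{-1}y,\qquad\xi_{m+1}=\lambda_1\big(p(0)+\Lambda_1^{-1/2}\eta\big).$$
Let $\Phi$ be the resulting symplectomorphism from the new variables to the old ones. It does not involve the first $m$ pairs of coordinates.

The affine change turns $g_{m,\lambda_1}$ into a metric $\tilde g$. This metric is obtained from $g_{m+1,\lambda_1}$ by replacing $dx_{m+1}^2$ with $\kappa^2dx_{m+1}^2$, so $\tilde g\le g_{m+1,\lambda_1}$. We write $\tilde U_t$ and $\tilde\chi_t$ for its balls and cutoffs centered at $\Phi^{-1}(\rho_1)$.

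A single unitary operator conjugates each $c^{\mathrm w}$ to an operator $\tilde c^{\mathrm w}$. Since $\lambda_1^2\Lambda_1^{-2}\le1$,
$$\tilde c\in S(\lambda_1^2,\tilde g),\qquad\tilde c-c\circ\Phi\in S(1,\tilde g). \tag{5.4}$$
We add a constant to $\tilde b$ to make it nonnegative.

Choose a fixed small $r_1>0$ such that $\Phi(\tilde U_{r_1})\subset U_{r_0/2}(\rho_1)$ and the identity of Lemma 2.3 holds on $\tilde U_{r_1}$. On this ball, (5.1) and (5.4) give
$$\xi_{m+1}^2\le C\,V\circ\Phi\le C'\Big(1+\sum_{\alpha\in\mathcal A_m}|\partial_x^\alpha\tilde b|\Big). \tag{5.5}$$

The *bends* of the cut consist of the symbols $\tilde c$, the parameters $\kappa$ and $\lambda_1$, the radius $r_1/2$, and any center in $\tilde U_{r_1/2}$. They are configurations of rank $m+1$:

- (5.4) gives (C1), and it transfers (C2) and (C3) for $i\le m$.
- For $i=m+1$, (C2) holds because $\partial_{x_{m+1}}^K\tilde c\in S(\lambda_1^2\kappa^K,\tilde g)\subset S(1,\tilde g)$.
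- For $i=m+1$, (C3) is (5.5).

**Lemma 5.3.** *If the family of bends is regular, so is the family of nondegenerate cuts.*

*Proof.* Let $t\le r_1$. Apply Lemma 3.2 for the constant metric $g_{m+1,\lambda_1}$, with $E=\tilde U_{t/4}$, radius $t/4$, $\psi_0=\tilde\chi_{t/4}$ and $\psi_1=\tilde\chi_t$. We obtain
$$\|\tilde\chi_{t/4}^{\mathrm w}\tilde Tv\|\le C\Big(\sum_{j\le N}\|\tilde\chi_t^{\mathrm w}\tilde B^jv\|+\|v\|\Big).$$
The map $\Phi$ is uniformly bi-Lipschitz from $\tilde g$ to $g_{m,\lambda_1}$. Given a small radius $r$, take $t=r/C$ and $r'=t/C$ with $C$ large. By the support statement in Proposition 2.2, the following hold modulo $O(\lambda_1^{-\infty})$:

- the conjugate of $\chi_{r'}$ is supported where $\tilde\chi_{t/4}=1$;
- the conjugate of $\chi_r$ equals $1$ on $\operatorname{supp}\tilde\chi_t$.

Undoing the conjugation gives (3.1). ∎

### 5.3. Induction on the rank

We call a family *dominated* if it satisfies (D) and, for every $r$, the family of bends of its cuts is empty or dominated. This recursive definition makes sense because bending raises the rank.

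**Proposition 5.4.** *A dominated family is regular.*

*Proof.* We argue by descending induction on the rank $m$. Fix $r$ and form the cuts. The members that were set aside, and the cuts that are not nondegenerate, are regular by Proposition 4.1. If there are nondegenerate cuts, then $m<d$, and their bends form a dominated family of rank $m+1$. This family is regular by induction. We conclude by Lemmas 5.3 and 5.2. ∎

## 6. Almost diagonalization: proof of Theorem II

Fix $l\ge0$ and an integer $K\ge4/\varepsilon$. For $\Lambda^\varepsilon\le\mu\le\Lambda^2$, put
$$\kappa=\mu^{-1/2},\qquad\lambda=\kappa\Lambda .$$
Then $g_{0,\lambda}=\Lambda^{-1}|d\rho|^2$ and $\Lambda^2\kappa^K\le1$. Consider the system with
$$B=b^{\mathrm w}/\mu,\qquad T=(b^{\mathrm w}/\mu)^l(a^{\mathrm w}/\mu).$$
Letting $(\Lambda,a,b)$, $\mu$ and the center $\rho_0\in\mathbf R^{2d}$ vary, we get a family of rank $0$. We call it the *initial family*, and we show that it is dominated under either assumption.

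### 6.1. Quadratic forms

Under Assumption A, the initial family satisfies the hypothesis of the next lemma.

**Lemma 6.1.** *A family of configurations is dominated if*
$$|(a_j^{\mathrm w}u,u)|\le CE_b(u),\qquad1\le j\le k. \tag{6.1}$$

*Proof.* Cutting and bending replace each $c^{\mathrm w}$ by $S^*c^{\mathrm w}S+O(1)$, with one bounded operator $S$ for the whole system. For a bend, $S$ is unitary. For a cut, apply (2.1) first to $\psi$ with the metric $g$, and then to $\chi_{2r_0,\rho_1}$ with the metric $G$. Both operations therefore preserve (6.1), and it suffices to show that (6.1) implies (D).

Put $L=mK+4$. By (C1) and (C2), the Euclidean derivatives of $c$ of order $L$ are bounded on $U_R(\rho_0)$. Let $\rho_1\in U_{R/2}(\rho_0)$, and let $\pi_c$ be the Taylor polynomial of $c$ at $\rho_1$ of degree $L-1$. If the $x$-component of $\zeta\in\mathbf R^{2d}$ has length at most $R/4$, then
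$$|(c-\pi_c)(\rho_1+\zeta)|\le C\langle\zeta\rangle^{L+4}. \tag{6.2}$$
When $\rho_1+\zeta\in U_R(\rho_0)$, this is Taylor's formula. Otherwise $|\zeta|^2\ge R^2\lambda/8$, and we use $|c|+|\pi_c|\le C\lambda^2\langle\zeta\rangle^L$.

Fix a normalized function in $C_c^\infty(\mathbf R^d)$ supported in the ball of radius $R/8$, and let $W$ be its Wigner function. Then $W$ is a Schwartz function, $\int W=1$, and the position variable has length at most $R/8$ on $\operatorname{supp}W$. The quadratic form of $c^{\mathrm w}$, evaluated on the phase space translate of this function by $\rho$, equals
$$\mathcal Wc(\rho):=\int c(\rho+\zeta)W(\zeta)\,d\zeta .$$
By (6.2), $\mathcal Wc=\mathcal W\pi_c+O(1)$ on the Euclidean ball $|\rho-\rho_1|\le R/8$. On that ball, (6.1) therefore gives $|\mathcal W\pi_{a_j}|\le C(1+|\mathcal W\pi_b|)$.

The operator $\mathcal W$ is invertible on polynomials of degree less than $L$, since $\mathcal W-\mathrm{Id}$ lowers the degree. By equivalence of norms on this space,
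$$|a_j(\rho_1)|\le C_s\Big(1+\sup_{|\rho-\rho_1|\le s}|\pi_b(\rho)|\Big)\le C_s'\Big(1+\sup_{|\rho-\rho_1|\le s}b(\rho)\Big)$$
for $0<s\le R/8$. This is (D). ∎

### 6.2. Testing boxes

**Lemma 6.2.** *Under Assumption B, the initial family is dominated.*

*Proof.* We use the following consequence of Taylor's formula. If $f\ge0$ and its derivatives of some fixed order are bounded on the unit ball, then
$$\max_{|\zeta|\le1}f\le C_s\big(1+\max_{|\zeta|\le s}f\big). \tag{6.3}$$
Translates of the unit ball are testing boxes, and $b/\mu$ has bounded fourth derivatives. Hence the initial family satisfies (D).

Write $c^0$ for the symbols of the initial system. Consider a configuration of rank $m$ and parameter $\lambda$ obtained from it by cuts and bends, and let $\Theta$ be the composition of all the canonical transformations used. By (5.4), $c=c^0\circ\Theta+O(1)$ on the ball of the configuration.

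Moreover, all derivatives of positive order of $\Lambda^{-1/2}\Theta$ are bounded with respect to
$$\hat g_{m,\lambda}=\kappa^2|dx|^2+\lambda^{-2}|d\xi|^2+\kappa\lambda^{-1}|dY|^2 .$$
This holds initially. It survives a cut because $\lambda_1\le C\lambda$. It survives a bend because the Hamiltonian flow has bounded derivatives for the metric $\Lambda_1^{-1}|dY|^2$, and the affine change turns $\hat g_{m,\lambda_1}$ into $\hat g_{m+1,\lambda_1}$.

Now suppose that a family of cuts obtained in this way satisfies (D). We prove (D) for the bends.

*Case $\kappa\lambda_1\ge1$.* Here $\hat g_{m+1,\lambda_1}\le\kappa^2|d\rho|^2$. The map $\Psi(\zeta)=\Theta(\rho+\zeta)$ therefore satisfies
$$|\partial^\alpha\Psi|\le C_\alpha\Lambda^{1/2}\kappa^{|\alpha|},\qquad\alpha\ne0.$$
Since $\kappa\le\Lambda^{-\varepsilon/2}$, it defines a testing box. The derivatives of $b^0\circ\Psi$ of order $K$ are $O(\Lambda^2\kappa^K)=O(1)$. Assumption B and (6.3) give (D).

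*Case $\kappa\lambda_1<1$.* The symbol $b$ of the cut has bounded second derivatives in $(\xi,Y)$, so $\sqrt b$ is Lipschitz in these variables. Thus (D) holds for the cut with the supremum taken over the variables $x_1,\dots,x_m$ only. The map $\Phi$ does not involve these variables, so (5.4) transfers the inequality to the bends. ∎

### 6.3. End of the proof

By Proposition 5.4, the initial family is regular. Lemma 3.2, with $E=\mathbf R^{2d}$ and $\psi_0=\psi_1=1$, gives (1.4) for $\Lambda^\varepsilon\le\mu\le\Lambda^2$. For $\mu\ge\Lambda^2$, (1.4) is trivial.

We apply (1.4) with $\mu=\mu_j$ on the range of $\Pi_j$, for all exponents up to $l$. This gives $\|P^la^{\mathrm w}\Pi_j\|\le C_l\mu_j^{l+1}$, and hence
$$\|\Pi_ia^{\mathrm w}\Pi_j\|\le C_l\,2^{-l(i-j)}\mu_j .$$
This is (1.3) for $i\ge j$. For $i\le j$, use $\bar a$ and take adjoints.

Finally, if $l\ge|s|+2$, then $\|\Pi_iP^sa^{\mathrm w}P^{-s-1}\Pi_j\|\le C2^{-|i-j|}$. Schur's test completes the proof. ∎

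## 7. General metrics: proof of Theorem I

Fix a small $r$. Choose points $\rho_\nu$ such that the balls $U_{8r}(\rho_\nu)$ have bounded overlap, and real symbols $\varphi_\nu\in S(1,g)$, supported in $U_r(\rho_\nu)$, with $\sum\varphi_\nu^2=1$. Put
$$\Lambda_\nu=h_g(\rho_\nu)^{-1},\qquad\chi_\nu=\chi_{2r,\rho_\nu},\qquad a_\nu=\chi_\nu^2a,\qquad b_\nu=\chi_{8r,\rho_\nu}b .$$
In suitable linear symplectic coordinates, $g_{\rho_\nu}\le\Lambda_\nu^{-1}|d\rho|^2$; see [Hö, Lemma 18.6.4]. In these coordinates $a_\nu,b_\nu\in S(\Lambda_\nu^2,\Lambda_\nu^{-1}|d\rho|^2)$. We also have $\|\chi_\nu^{\mathrm w}v\|_{H_g^s}\le C\Lambda_\nu^s\|v\|$.

*Step 1: Local estimates.* Under Assumption A, we take $u=\chi_\nu^{\mathrm w}v$ and use (2.1), together with Proposition 2.1 for $b_\nu-\chi_\nu^2b\ge0$. This gives
$$|(a_\nu^{\mathrm w}v,v)|\le C\big(E_{b_\nu}(v)+\Lambda_\nu^\varepsilon\|v\|^2\big).$$

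Under Assumption B, consider a testing box for $\Lambda_\nu^{-1}|d\rho|^2$ that meets $\operatorname{supp}\chi_\nu$. Its diameter for $g_{\rho_\nu}$ is $O(\Lambda_\nu^{-\varepsilon/2})$. If $\Lambda_\nu$ is large, it is a testing box for $g$ on which $b_\nu=b$. If $\Lambda_\nu$ is bounded, so is $a_\nu$. Thus $(a_\nu,b_\nu)$ satisfies Assumption B.

In both cases, Theorem II gives, uniformly in $\nu$,
$$\|a_\nu^{\mathrm w}v\|\le C\big(\|b_\nu^{\mathrm w}v\|+\Lambda_\nu^\varepsilon\|v\|\big). \tag{7.1}$$

*Step 2: Summation.* Put $\theta_\nu=\varphi_\nu^2$. By locality, $a-\sum_\nu\chi_\nu\#a_\nu\#\theta_\nu\in S(1,g)$. The row $(\chi_\nu^{\mathrm w})$ is bounded, so (7.1) yields
$$\|a^{\mathrm w}u\|^2\le C\sum_\nu\big(\|b_\nu^{\mathrm w}\theta_\nu^{\mathrm w}u\|^2+\Lambda_\nu^{2\varepsilon}\|\theta_\nu^{\mathrm w}u\|^2\big)+C\|u\|^2 .$$
Since $\sum\Lambda_\nu^{2\varepsilon}\theta_\nu\#\theta_\nu\in S(h_g^{-2\varepsilon},g)$, the terms containing $\Lambda_\nu$ contribute at most $C\|u\|_{H_g^\varepsilon}^2$.

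For the other terms, we have the identity of columns
$$(b_\nu\#\theta_\nu)_\nu=(\theta_\nu\#b)_\nu-i(\{b,\theta_\nu\})_\nu\quad\text{modulo }S(1,g).$$
Glaeser's inequality gives $\sum\{b,\theta_\nu\}^2\le Ch_g^2|\nabla b|_g^2\le Cb$. By (2.2),
$$\sum_\nu\|b_\nu^{\mathrm w}\theta_\nu^{\mathrm w}u\|^2\le C\big(\|b^{\mathrm w}u\|^2+E_b(u)\big)\le C\big(\|b^{\mathrm w}u\|^2+\|u\|^2\big).$$
The same argument applies to $\bar a$, and (1.2) follows.

*Step 3: The converse.* Assume (1.2). By taking real and imaginary parts, we may suppose that $a$ is real. We have $b\#\chi_\nu=\chi_\nu\#b_\nu-i\{b,\chi_\nu\}$ modulo $S(1,g)$, and $\{b,\chi_\nu\}^2\le Cb_\nu$.

Apply (1.2) to $\chi_\nu^{\mathrm w}v$, and use (2.1) and (2.2). We obtain
$$\|a_\nu^{\mathrm w}v\|\le C\|P_\nu v\|,\qquad P_\nu=b_\nu^{\mathrm w}+C\Lambda_\nu^\varepsilon\ge\Lambda_\nu^\varepsilon.$$
The square root is operator monotone, so $\pm a_\nu^{\mathrm w}\le CP_\nu$. We test this inequality on $\varphi_\nu^{\mathrm w}u$ and sum over $\nu$. As in (2.1), the sums $\sum\varphi_\nu\#a_\nu\#\varphi_\nu$ and $\sum\varphi_\nu\#b_\nu\#\varphi_\nu$ equal $a$ and $b$ modulo $S(1,g)$. This gives Assumption A. ∎

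## 8. Examples of application: proofs

### 8.1. The corollaries

*Proof of Corollary 1.1.* We may assume that $a$ is real and $\varepsilon\le1$. The case $s=0$ is Theorem I. For $c=a$ or $c=b$,
$$\langle\xi\rangle^s\#c\#\langle\xi\rangle^{-s}=c-ip_c\quad\text{modulo }S^0_{1,0},\qquad p_c=\langle\xi\rangle^{-s}\{\langle\xi\rangle^s,c\}.$$
Glaeser's inequality for $b\pm a$ gives $p_c^2\le Cb$. By (2.2), $\|p_c^{\mathrm w}v\|\le\frac12\|b^{\mathrm w}v\|+C\|v\|$. It remains to apply the case $s=0$ to $v=\langle D\rangle^su$. ∎

*Proof of Corollary 1.2.* Apply Theorem I with $\varepsilon=\delta$, and use $\|u\|_{H_g^\delta}^2\le CE_b(u)\le C(\|b^{\mathrm w}u\|^2+\|u\|^2)$. ∎

*Proof of Corollary 1.3.* Write $X_j=ip_j^{\mathrm w}+f_j$, where $p_j$ is real and linear in $\xi$ and $f_j$ is a function of $x$. Put $b=\sum p_j^2$. By (2.2), $\|X_ju\|^2+\|X_j^*u\|^2\le CE_b(u)$. Hence the Weyl symbol of $X_iX_j$ satisfies Assumption A.

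Also $\|(L+b^{\mathrm w})u\|^2\le CE_b(u)$, which implies $\|b^{\mathrm w}u\|\le C(\|Lu\|+\|u\|)$. We conclude by Theorem I. ∎

### 8.2. The loss cannot be removed

Let $V$ be a function on $\mathbf R$, bounded with all its derivatives, which vanishes on $(-\infty,0]$ and is positive elsewhere. On $\mathbf R^2$, take
$$a=\xi_1^2,\qquad b=\xi_1^2+V(x_1)\xi_2^2 .$$
If (1.1) held with $\varepsilon=0$, a Fourier transform in $x_2$ would give
$$\|v''\|\le C\big(\|-v''+\lambda^2Vv\|+\|v\|\big),\qquad v\in H^2(\mathbf R),$$
uniformly in $\lambda$.

Let $f\ge0$ be a nonzero test function supported in $(-\infty,0)$, and put $v_\lambda=(D^2+\lambda^2V+1)^{-1}f$. Then $v_\lambda$ would be bounded in $H^2$, and $\lambda^2\int V|v_\lambda|^2\le\|f\|^2$. A weak limit $v$ as $\lambda\to\infty$ would vanish on $[0,\infty)$, so that $v(0)=v'(0)=0$. It would also solve $-v''+v=f$ on $(-\infty,0)$. Integrating against $e^x$ gives $\int fe^x\,dx=0$, a contradiction.

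## Appendix A. The theorems of Egorov and Darboux

*Proof of Proposition 2.2.* This is classical; see [Zw, Chapter 11]. We follow the method of [Pr], which combines a Dyson expansion with Beals' theorem.

Let $\mathcal U_t$ solve $i\partial_t\mathcal U_t=q_t^{\mathrm w}\mathcal U_t$ with $\mathcal U_0=\mathrm{Id}$, and put $\mathcal U=\mathcal U_1$. Let $\phi_{t,s}$ be the classical flow from time $s$ to time $t$. After rescaling $Y$ by $\Lambda^{1/2}$, the Hamiltonian vector field is bounded with all its derivatives. Composition with $\phi_{t,s}$ is therefore uniformly continuous on $S(1,\gamma)$.

The map
$$\mathcal R_sc=i(q_s\#c-c\#q_s)-\{q_s,c\}$$
sends $S(1,\gamma)$ to $S(\Lambda^{-2},\gamma)$, and it preserves supports modulo any power of $\Lambda^{-1}$. Differentiating $\mathcal U_s^*(c\circ\phi_{t,s})^{\mathrm w}\mathcal U_s$ in $s$ gives
$$\mathcal U_t^*c^{\mathrm w}\mathcal U_t=(c\circ\phi_{t,0})^{\mathrm w}+\int_0^t\mathcal U_s^*\big(\mathcal R_s(c\circ\phi_{t,s})\big)^{\mathrm w}\mathcal U_s\,ds .$$
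After $N$ iterations we obtain explicit symbols with the stated properties, and a remainder. The remainder is an integral of operators $\mathcal U_s^*e^{\mathrm w}\mathcal U_s$ with $e\in S(\Lambda^{-2N},\gamma)$.

For $j\ge1$, the $j$-fold commutators of $q_s^{\mathrm w}$ with the position and momentum operators are $O(\Lambda^{1-j/2})$. By Duhamel's formula and induction, those of $\mathcal U_s$ are $O(\Lambda^{j/2})$. Beals' theorem [Be] bounds each derivative of a Weyl symbol by the norms of finitely many such commutators of the operator. Taking $N$ large thus bounds any prescribed seminorm of the remainder by any prescribed power of $\Lambda^{-1}$. ∎

*Proof of Lemma 2.3.* We use Moser's path method. Put $p_t=(1-t)(p(0)+\eta)+tp$. Since $H_{p_t}(0)=\partial_y$, the transport equation
$$H_{p_t}q_t=\partial_tp_t,\qquad q_t|_{y=0}=0,$$
has a solution on a fixed neighborhood of $0$, with uniform bounds. As $\partial_tp_t(0)=0$, we have $dq_t(0)=0$.

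After cutting off $q_t$ away from $0$, its flow $\phi_t$ fixes $0$. Near $0$,
$$\partial_t(p_t\circ\phi_t)=(\partial_tp_t-H_{p_t}q_t)\circ\phi_t=0 .$$
Hence $p\circ\phi_1=p(0)+\eta$ there. ∎
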